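\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\R}{{\bf R}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{{\rm dist}}
\newcommand{\Lip}{{\rm Lip}}
\newcommand{\Proof}{\underbar{Proof}{\hskip 0.1in}}
\newcommand{\Note}{{\bf Note}{\hskip 0.1in}}
\title{SHARP DIMENSION ESTIMATES\\ FOR ELLIPTIC MEASURE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study how singular the elliptic measure of a divergence form
operator with measurable coefficients can be on a $C^1$ boundary in
$\R^N$. If the eigenvalues of the coefficient matrix lie between $1/K$
and $K$, we prove that the measure has dimension at least $N-1-k^2$,
where $k=(K-1)/(K+1)$, and we bound its multifractal spectrum. This
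extends to all dimensions the planar theorems of Prause and Smirnov,
which were obtained by means of holomorphic motions. Our exponents
depend only on the ellipticity in the normal direction, and in terms of
that quantity both bounds are optimal for every $N$ and $K$. We also
find the optimal pointwise bounds on the Green function at the boundary
and the optimal rate of spectral convergence for this class of
operators.
\par
keywords: elliptic measure, Hausdorff dimension, multifractal spectrum,
measurable coefficients, boundary decay, Hardy inequality, spectral
convergence.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Let $H=-\nabla\cdot A\nabla$ act in a bounded region $U\subseteq\R^N$
with $C^1$ boundary, where $A$ is a real symmetric matrix with
measurable entries and
\begin{equation}
K^{-1}\le A(x)\le K . \tag{E}
\end{equation}
Let $G$ be the Dirichlet Green function and $\omega$ the elliptic
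measure of $H$, both with a fixed pole. Caffarelli, Fabes and Kenig
\cite{CFK} and Modica and Mortola \cite{MM} discovered that $\omega$
may be singular with respect to surface measure, however smooth the
boundary is. The rate at which $G$ decays can then vary from one
boundary point to another. We ask how small a set can carry $\omega$,
and how large the set of points with a given rate of decay can be.
Throughout the paper $K>1$ and
\[
k:=\frac{K-1}{K+1},\qquad \kappa:=1-k^2=\frac{4K}{(K+1)^2}.
\]

If $N=2$ and $\det A=1$ then $\omega$ is, up to conformal mapping, the
image of arc length under a quasisymmetric map. Such maps can be
singular \cite{BA} and can lower dimension \cite{T}. Building on
Smirnov's proof that $k$-quasicircles have dimension at most $1+k^2$
\cite{S}, Prause \cite{P} obtained the lower bound $1-k^2$ for the
dimension of the image measure. Prause and Smirnov \cite{PS} then
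bounded its multifractal spectrum. See \cite{GM} for other applications
of quasiconformal maps to planar elliptic measure.

These proofs depend on holomorphic motions, which are not available for
$N\ge3$. In that case the classical estimate is
$\dim\omega\ge N-2+\alpha_0$, where $\alpha_0$ is a H\"older exponent
supplied by the theory of De Giorgi, Nash and Moser. Guerra \cite{G}
has recently shown that the best interior exponent in that theory is
exponentially small in $K$. A better estimate can be extracted from the
work of Davies \cite{D}, who used Hardy's inequality to prove $L^2$
boundary decay with the power $\eps^{2+1/K}$ in $C^2$ regions. This
leads to $\dim\omega\ge N-2+1/K$, in which the loss of dimension is
linear in $k$. We know of no earlier bound in higher dimensions with a
quadratic loss.

We prove that for all $N\geq 2$
\begin{equation}
\dim\omega\ge N-1-k^2 . \label{intro1}
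\end{equation}
If $\alpha<\kappa$ or $\alpha>1/\kappa$, we also prove that the
boundary points at which $G$ decays like $\dist(x,\partial U)^\alpha$
form a set of dimension at most
\begin{equation}
N-1-\mu(\alpha),\qquad\mbox{where}\qquad
\mu(\alpha):=\frac{(1-\sqrt{\kappa\alpha})^2}{k^2}. \label{intro2}
\end{equation}
For $N=2$ these are exactly the expressions in \cite{P,PS}. The
codimensions $k^2$ and $\mu(\alpha)$ are independent of $N$.

The proofs, in Section 3, rest on one weighted energy estimate. It uses
powers of solutions as test functions, as in Moser's work \cite{Mo},
and singular weights at the boundary, as in \cite{D}. The gain comes
from adding the inequality for $H$ to one for the Laplacian
\emph{before} applying the Cauchy--Schwarz inequality. As a result the
exponents depend on $A$ only through the number
$\nu\cdot(A+A^{-1})\nu$, where $\nu$ is the normal. We may therefore
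replace (E) by the weaker condition (N) of Section 2.

In Section 4 we construct uniformly elliptic operators which show that
under (N) both (\ref{intro1}) and (\ref{intro2}) are optimal, for every
$K$, every $N$ and every $C^1$ region. This should be contrasted with
the theorem of Hedenmalm and Ivrii \cite{He,I} that Smirnov's bound for
quasicircles is not sharp for small $k$. In view of their work we do
not expect our exponents to be optimal in the smaller class (E), and we
do not determine the best exponents for that class.

Section 5 finds the optimal rate of convergence in the eigenvalue
problem of \cite{D} under the condition (N). Section 6 extends
(\ref{intro1}) to regions with irregular boundaries.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Definitions}

Let $U$ be a bounded connected open set in $\R^N$, where $N\ge2$, and
put $d(x):=\dist(x,\partial U)$. By a \emph{coefficient matrix} we mean
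a measurable function $A$ with values in the real symmetric matrices,
such that $\Lambda^{-1}\le A\le\Lambda$ for some finite $\Lambda$. The
value of $\Lambda$ affects our multiplicative constants but none of our
exponents. We define $H$ by the form
\[
Q(f):=\int_U A\nabla f\cdot\nabla f
\]
on $W^{1,2}_0(U)$. All functions are real.

Fix $x_0\in U$, and let $G$ and $\omega$ be the Green function and the
elliptic measure with pole $x_0$. Thus $\int\varphi\,{\rm d}\omega$ is
the value at $x_0$ of the solution of $Hu=0$ with boundary values
$\varphi$. We write $\dim$ for Hausdorff dimension and put
\[
\dim\omega:=\inf\{\dim S: S\mbox{ is Borel and }\omega(S)>0\}.
\]

Except in Lemma \ref{key} and Section 6 we assume that $\partial U$ is
$C^1$. Let $\nu$ be the inward unit normal, extended continuously to
$\overline U$. Our main hypothesis is
\begin{equation}
\lim_{r\to0}\ \mathop{\rm ess\,sup}_{d(x)<r}\
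\nu\cdot(A+A^{-1})\nu\ \le\ M:=K+K^{-1}. \tag{N}
\end{equation}
This does not depend on the extension of $\nu$, and it follows from
(E). We record that
\[
M=2\,\frac{1+k^2}{1-k^2},\qquad M+2=\frac4\kappa .
\]
The hypothesis enters through the Cauchy--Schwarz inequality
\begin{equation}
|(A+I)\xi\cdot\zeta|^2\le
(A\xi\cdot\xi)\,\big(\zeta\cdot(A+2I+A^{-1})\zeta\big),
\qquad \xi,\zeta\in\R^N. \label{cs}
\end{equation}

Besides the interior theory in \cite[Ch.~8]{GT} we use three standard
facts. For $z\in\partial U$ and small $r>0$ put $z_r:=z+r\nu(z)$. The
first fact is that
\begin{equation}
\omega(B(z,r))\asymp r^{N-2}G(z_r), \label{cfms}
\end{equation}
where $\asymp$ means that the ratio of the two sides lies between
positive constants. The second is the boundary Harnack principle: two
positive solutions which vanish continuously on a boundary ball are
comparable near its centre. For both see \cite{CFMS} and
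\cite[Section 1.3]{Ke}. The third is the existence of a regularised
distance \cite{L}. This is a function
$\rho\in C^1(\overline U)\cap C^2(U)$ such that $\rho\asymp d$,
$\nabla\rho$ is a positive multiple of $\nu$ on $\partial U$, and
$d\,|\nabla^2\rho|\to0$ as $d\to0$.

The decay exponents at $z\in\partial U$ are
\[
\underline\alpha(z):=\liminf_{r\to0}\frac{\log G(z_r)}{\log r},\qquad
\overline\alpha(z):=\limsup_{r\to0}\frac{\log G(z_r)}{\log r}.
\]
By (\ref{cfms}), adding $N-2$ to these gives the lower and upper local
dimensions of $\omega$. The exceptional sets which we study are
\[
S_\alpha:=\begin{cases}
\{z:\underline\alpha(z)\le\alpha\}&\mbox{if }0<\alpha<\kappa,\\
\{z:\overline\alpha(z)\ge\alpha\}&\mbox{if }\alpha>1/\kappa .
\end{cases}
\]

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The main theorems}

Our first lemma requires no regularity of $\partial U$. Given a small
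$r_0>0$ put $D:=\{x\in U:d(x)<r_0\}$. Let $\eta$ be a Lipschitz
function with $0\le\eta\le1$, equal to $1$ where $d\le r_0/3$ and to
$0$ where $d\ge2r_0/3$. Differential inequalities in $D$ are tested
against bounded non-negative functions in $W^{1,2}_0(D)$.

\begin{lemma}\label{key}
Let $A$ and $B$ be coefficient matrices. Let $u\ge0$ and $h>0$ be
bounded continuous functions in $W^{1,2}(D)$ with
$\eta u\in W^{1,2}_0(D)$. Suppose that for some constants $\lambda\ge0$
and $\kappa_0>0$ we have
\[
-\nabla\cdot A\nabla u\le\lambda u\,B\nabla h\cdot\nabla h,\qquad
-\nabla\cdot B\nabla h\ge0
\]
and
\begin{equation}
|(A+B)\nabla u\cdot\nabla h|^2\le\frac4{\kappa_0}
(A\nabla u\cdot\nabla u)(B\nabla h\cdot\nabla h) \label{angle}
\end{equation}
in $D$. If $q>1$, $s>0$ and
\begin{equation}
\kappa_0(q-1)(s+1)>qs \label{range}
\end{equation}
then
\[
\int_{\{u>0\}}\eta\,u^{q-2}h^{-s}|\nabla u|^2
+\int_D\eta\,u^qh^{-s-2}|\nabla h|^2<\infty .
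\]
\end{lemma}

\Proof For $0<\delta<1$ put $h_\delta:=h+\delta$ and
\[
I_1:=\int_{\{u>0\}}\eta\,u^{q-2}h_\delta^{-s}A\nabla u\cdot\nabla u,
\qquad
I_2:=\int_D\eta\,u^qh_\delta^{-s-2}B\nabla h\cdot\nabla h .
\]
Clearly $I_2<\infty$. Every term below which contains $\nabla\eta$ is
bounded independently of $\delta$, because $h$ is bounded away from
zero on the support of $\nabla\eta$. We denote such terms by $C$.

We test the inequality for $u$ against
$\eta(u^{q-1}-t)_+h_\delta^{-s}$, where $t>0$, and let $t\to0$. By
monotone and dominated convergence $I_1<\infty$ and
\[
(q-1)I_1\le s\int_D\eta\,u^{q-1}h_\delta^{-s-1}A\nabla u\cdot\nabla h
+\lambda\int_D\eta\,u^qh_\delta^{-s}B\nabla h\cdot\nabla h+C .
\]
For any $\eps>0$ the second integral is at most $\eps^2I_2+C_\eps$, as
one sees by treating the sets $h_\delta\le\eps$ and $h_\delta>\eps$
separately. Testing the inequality for $h$ against
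$\eta u^qh_\delta^{-s-1}$ gives
\[
(s+1)I_2\le q\int_D\eta\,u^{q-1}h_\delta^{-s-1}B\nabla u\cdot\nabla h+C .
\]
We divide these two bounds by $s$ and $q$ respectively, add them, and
then apply (\ref{angle}). This yields
\[
\frac{q-1}sI_1+\Big(\frac{s+1}q-\frac{\lambda\eps^2}s\Big)I_2
\le2\Big(\frac{I_1I_2}{\kappa_0}\Big)^{1/2}+C_\eps .
\]
By (\ref{range}) the product of the two coefficients on the left
exceeds $1/\kappa_0$ if $\eps$ is small. Hence $I_1+I_2$ is bounded
independently of $\delta$, and we let $\delta\to0$.

\medskip
We apply the lemma twice, exchanging the roles of $H$ and the
Laplacian. Put
\[
\beta(q):=\frac q{1+k^2(q-1)} .
\]

\begin{theorem}\label{moments}
Assume {\rm(N)}. If $q>1$ or $1-k^{-2}<q<0$, and if $\beta<\beta(q)$,
then
\begin{equation}
\int_{\{x:d(x)<r\}}\frac{G^q}{d^{1+\beta}}<\infty \label{mom}
\end{equation}
for all small enough $r>0$.
\end{theorem}

\Proof In both ranges of $q$ the condition $\beta<\beta(q)$ is
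equivalent to
\begin{equation}
\kappa(q-1)\beta>q(\beta-1). \label{betacond}
\end{equation}
Choose $\kappa_0<\kappa$ so close to $\kappa$ that this remains true
with $\kappa_0$ in place of $\kappa$. Let $\gamma\ne1$ be close to $1$.
Then $\rho^\gamma\in W^{1,2}_0(U)$, and
\[
\Delta\rho^\gamma=\gamma\rho^{\gamma-2}
\big((\gamma-1)|\nabla\rho|^2+\rho\Delta\rho\big)
\]
has the sign of $\gamma-1$ in $D$ if $r_0$ is small. The direction of
$\nabla\rho$ tends uniformly to $\nu$ at the boundary. Reducing $r_0$
further, we deduce from (N) and (\ref{cs}) that
\[
|(A+I)\xi\cdot\nabla\rho|^2\le\frac4{\kappa_0}
(A\xi\cdot\xi)|\nabla\rho|^2
\]
almost everywhere in $D$, for all $\xi\in\R^N$.

If $q>1$ then $\beta(q)>1$, so we may assume that $\beta>1$. We use
Lemma \ref{key} with $u=G$, $B=I$, $h=\rho^\gamma$, $\gamma<1$ and
$s=\beta-1$. The second integral in the lemma shows that
$G^qd^{-2-\gamma(\beta-1)}$ is integrable near the boundary.

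If $q<0$ then $\beta<0$. We use the lemma with the matrices $I,A$ in
place of $A,B$, with $u=\rho^\gamma$, $\gamma>1$ and $h=G$, and with
the exponents $1-\beta$ and $-q$ in place of $q$ and $s$. Condition
(\ref{range}) again reduces to (\ref{betacond}) for $\kappa_0$. This
time the first integral shows that $G^qd^{-2-\gamma(\beta-1)}$ is
integrable near the boundary.

In both cases $\beta$ can be taken arbitrarily close to $\beta(q)$ and
$\gamma$ arbitrarily close to $1$, which proves (\ref{mom}).

\begin{theorem}\label{main}
Assume {\rm(N)}, or in particular {\rm(E)}. Then
$\underline\alpha\ge\kappa$ almost everywhere with respect to $\omega$,
and
\[
\dim\omega\ge N-1-k^2 .
\]
If $0<\alpha<\kappa$ or $\alpha>1/\kappa$ then
\[
\dim S_\alpha\le N-1-\mu(\alpha),
\]
the set being empty when the right-hand side is negative. In particular
$\overline\alpha\le1/\kappa$ almost everywhere with respect to surface
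measure.
\end{theorem}

\Proof For each small $r$ of the form $2^{-j}$ let $Z_r$ be a maximal
$r$-separated subset of $\partial U$. The balls $B(z_r,r/4)$ with
$z\in Z_r$ have bounded overlap, and $d\asymp r$ on each of them. So
(\ref{mom}) and Harnack's inequality give
\begin{equation}
\sum_{z\in Z_r}G(z_r)^q\le Cr^{\beta+1-N}. \label{sum}
\end{equation}
For real $a$ let $Z_r(a)$ be the set of $z\in Z_r$ such that
$G(z_r)^q\ge r^{aq}$. Then
\begin{equation}
\#Z_r(a)\le Cr^{\beta-aq+1-N}. \label{count}
\end{equation}
Let $T(a)$ be the set of boundary points which lie in
$\bigcup_{z\in Z_r(a)}B(z,r)$ for infinitely many $r$. Harnack's
inequality also shows that $G(w_t)\asymp G(z_r)$ if $w\in\partial U$,
$|w-z|<r$ and $r\le t\le2r$. Therefore $T(a)$ contains
$\{\underline\alpha<a\}$ if $q>1$, and contains
$\{\overline\alpha>a\}$ if $q<0$.

If $q>1$ then (\ref{cfms}) and (\ref{sum}) imply
\[
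\sum_{z\in Z_r(a)}\omega(B(z,r))
\le Cr^{N-2-a(q-1)}\sum_{z\in Z_r}G(z_r)^q
\le Cr^{\beta-1-a(q-1)} .
\]
Now
\[
\frac{\beta(q)-1}{q-1}=\frac\kappa{1+k^2(q-1)}\to\kappa
\]
as $q\to1$. Given $a<\kappa$ we can therefore choose $q$ and $\beta$ so
that the last power of $r$ is positive, and then $\omega(T(a))=0$ by
the Borel--Cantelli lemma. Thus the lower local dimension of $\omega$
is at least $N-2+\kappa$ almost everywhere. The bound on $\dim\omega$
follows by the mass distribution principle.

For the second statement, (\ref{count}) shows that
$\dim T(a)\le N-1-(\beta-aq)$, and that $T(a)$ is empty if this number
is negative. We define $q$ by
\begin{equation}
1+k^2(q-1)=\sqrt{\kappa/\alpha}. \label{legendre}
\end{equation}
Then $q>1$ if $\alpha<\kappa$, and $1-k^{-2}<q<0$ if $\alpha>1/\kappa$.
Moreover
\begin{equation}
\beta(q)-\alpha q=k^2\beta(q)^2=\mu(\alpha). \label{legendre2}
\end{equation}
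We finish by letting $\beta\to\beta(q)$ and $a\to\alpha$, with
$a>\alpha$ in the first case and $a<\alpha$ in the second.

\begin{corollary}\label{pointwise}
Assume {\rm(N)} and put
\[
\alpha_-:=\frac{\big(1-k\sqrt{N-1}\big)_+^2}{1-k^2},\qquad
\alpha_+:=\frac{\big(1+k\sqrt{N-1}\big)^2}{1-k^2}.
\]
For every $\delta>0$ there is a constant $C$ such that
\[
C^{-1}d^{\,\alpha_++\delta}\le G\le Cd^{\,\alpha_--\delta}
\]
near $\partial U$.
\end{corollary}

\Proof If $0<\alpha<\alpha_-$ or $\alpha>\alpha_+$ then
$\mu(\alpha)>N-1$. With $q$ as in (\ref{legendre}), the set
$Z_r(\alpha)$ is then empty for small $r$ by (\ref{count}), and we
apply Harnack's inequality. If $\alpha_-=0$ the upper bound is trivial.

\medskip
\Note By the boundary Harnack principle the local conclusions about $G$
hold for every positive solution which vanishes on an open piece of the
boundary. For $N=2$ we have $\alpha_\pm=K^{\pm1}$, the familiar
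exponents of quasiconformal mapping.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Optimality of the exponents}

We construct a positive function $u$ and a divergence-free vector field
$F$ on a slab, and afterwards choose $A$ so that $A\nabla u=F$. The
idea of obtaining a singular elliptic measure from a change of
variables goes back to \cite{CFK}. Our map is built from a single
block, within which the horizontal scale shrinks more slowly than the
distance to the boundary.

Put $n:=N-1$, write points of $\R^N$ as $(y,t)$ with $y\in\R^n$, and
let $e$ be the unit vector in the $t$ direction.

\begin{lemma}\label{matrix}
Let $R>1$ and let ${\cal S}$ be a compact set of pairs
$(E,F)\in\R^N\times\R^N$, each of which satisfies
\begin{equation}
\max\{E_N^2,F_N^2\}+|E\cdot F-E_NF_N|<R\,E\cdot F. \label{pair}
\end{equation}
There is a Borel map $(E,F)\mapsto A$ from ${\cal S}$ into a compact
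set of positive definite symmetric matrices such that
\[
AE=F,\qquad e\cdot Ae<R,\qquad e\cdot A^{-1}e<R .
\]
\end{lemma}

\Proof We start with a single pair, and by scaling assume that
$E\cdot F=1$. Choose a basis $E,e_1,\dots,e_n$ of $\R^N$ with
$e_i\cdot F=0$. The dual basis has the form $F,f_1,\dots,f_n$. Write
\[
e=F_NE+\sum v_ie_i=E_NF+\sum w_if_i ,
\]
so that $v\cdot w=1-E_NF_N$. If $S$ is a positive definite $n\times n$
matrix then $A:=F\otimes F+\sum S_{ij}f_i\otimes f_j$ is positive
definite, $AE=F$, and
\[
e\cdot Ae=F_N^2+v\cdot Sv,\qquad e\cdot A^{-1}e=E_N^2+w\cdot S^{-1}w .
\]
If $v\cdot w\ne0$ we choose $S$ with $Sv=\pm w$, the sign being that of
$v\cdot w$. Both terms containing $S$ then equal $|v\cdot w|$. If
$v\cdot w=0$ we can make both arbitrarily small. In either case
(\ref{pair}) gives the required inequalities.

For a nearby pair $(E',F')$ put $Z:=F'-AE'$ and
\[
A':=A+\frac{Z\otimes E'+E'\otimes Z}{|E'|^2}
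-\frac{(Z\cdot E')\,E'\otimes E'}{|E'|^4}.
\]
This depends continuously on $(E',F')$ and satisfies $A'E'=F'$, so it
has the required properties on a compact neighbourhood of $(E,F)$.
Finitely many such neighbourhoods cover ${\cal S}$.

\medskip
The block depends on real numbers $m$ and $g$, which we call
\emph{admissible} if
\begin{equation}
0<m<n,\quad g\le1,\quad gm<1,\quad
k_0^2:=\frac{mg^2}{\big(1+\sqrt{(1-g)(1-gm)}\big)^2}<k^2. \label{adm}
\end{equation}
We fix such a pair and a number $k_1$ with $k_0<k_1<k$. For
$0<\eps<1$ define
\[
\theta(\xi):=(1-\xi^{-\eps})_+,\qquad
V(\xi):=\begin{cases}\xi&\mbox{if }0\le\xi\le1,\\
\xi^{1-g}\exp(g\theta(\xi)/\eps)&\mbox{if }\xi>1,\end{cases}
\]
so that $\xi V'/V=1-g\theta$. Let $1/\ell$ be a large odd integer. For
$\ell\le t\le1$ put
\[
b(t):=\min\{m,\ \eps\log(1/t),\ \eps\log(t/\ell)\},
\]
and define $\tau(t)$ by $t\tau'/\tau=b$ and $\tau(1)=1$. If $\ell$ is
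small then
\[
\tau_0:=\tau(\ell)=\ell^m\exp(m^2/\eps).
\]
Finally we define a $C^{1,1}$ function on $[0,1]\times[\ell,1]$ by
\[
W(x,t):=t\,\frac{V(x/\tau(t))}{V(1/\tau(t))}.
\]

\begin{lemma}\label{block}
If $\eps$ is small enough then almost everywhere
\begin{equation}
W_{xx}W_{tt}\le k_1^2W_{xt}^2,\qquad
0<W_x\le Ct\,W_{xt}, \label{b1}
\end{equation}
\begin{equation}
|tW_{tt}|\le CW_t,\qquad |xW_{xx}|\le CW_x . \label{b2}
\end{equation}
The choice of $\eps$ and the constant $C$ are independent of $\ell$.
\end{lemma}

\Proof Write $\theta=\theta(x/\tau)$, $\theta_1=\theta(1/\tau)$ and
$a=b(\theta_1-\theta)$, so that $0\le a\le m(1-\theta)$. Then
\[
p:=\frac{xW_x}W=1-g\theta,\qquad \sigma:=\frac{tW_t}W=1-ga .
\]
In this proof all constants depend only on $m$ and $g$. We have
$1-\theta\le p\le C$ and $|\sigma-1|\le Cp$, while $\sigma$ lies
between the positive numbers $1$ and $1-gm$. Since
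$0\le\xi\theta'(\xi)\le\eps(1-\theta(\xi))$ and $|tb'|\le\eps$, each of
$xp_x$, $tp_t$ and $t\sigma_t$ is $O(\eps p)$. Hence
\begin{align*}
x^2W_{xx}/W&=p(p-1)+O(\eps p),\\
t^2W_{tt}/W&=\sigma(\sigma-1)+O(\eps p),\\
xtW_{xt}/W&=p\sigma+O(\eps p).
\end{align*}
For small $\eps$ this proves every assertion except the first, and it
also gives
\[
\frac{W_{xx}W_{tt}}{W_{xt}^2}
=\frac{g^2\theta a}{(1-g\theta)(1-ga)}+O(\eps).
\]
The fraction on the right increases with $a$, so it is at most
\[
\frac{mg^2\,\theta(1-\theta)}
{\big((1-\theta)+(1-g)\theta\big)\big(\theta+(1-gm)(1-\theta)\big)} .
\]
By the Cauchy--Schwarz inequality the denominator is at least
\[
\theta(1-\theta)\big(1+\sqrt{(1-g)(1-gm)}\big)^2 .
\]
The fraction is therefore at most $k_0^2$, which is less than $k_1^2$.

\medskip
We now fix $\eps$. For the rest of this section constants are
independent of $\ell$ unless they carry the subscript $\ell$.

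On the cube $[-1,1]^n$ put $x:=|y|_\infty^n$, where
$|y|_\infty=\max_i|y_i|$, and define
\[
\Phi(y,t):=\Big(\frac{W_t(x,t)}x\Big)^{1/n}y,\qquad
u_0(y,t):=W_x(x,t).
\]
The functions $W_t/x$ and $W_x$ are independent of $x$ for
$x\le\tau(t)$. Also $W_t(1,t)=1$ and $W_{xt}\ge c_\ell>0$. It follows
that $\Phi$ and $u_0$ are Lipschitz, and that $\Phi(\cdot,t)$ is a
bi-Lipschitz map of the cube onto itself which fixes its boundary. We
extend $\Phi-y$ and $u_0$ to be $2\Z^n$-periodic in $y$.

In the coordinates $(x,y/|y|_\infty)$ Lebesgue measure is a product
measure, uniform in $x$, and $\Phi$ only replaces $x$ by $W_t$.
Therefore
\begin{equation}
\det D_y\Phi=W_{xt},\qquad
\det D_{y,t}(\Phi,u_0)=W_{xt}^2-W_{xx}W_{tt}. \label{jac}
\end{equation}
Put $\phi:=\Phi(\cdot,\ell)$. Because $b$ vanishes at both ends of
$[\ell,1]$ we have
\begin{equation}
\Phi(y,1)=y,\qquad u_0(y,1)=1,\qquad u_0(y,\ell)=\ell J(y),
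\label{ends}
\end{equation}
where
\[
J(y):=\det D\phi(y)=\frac{V'(x/\tau_0)}{\tau_0V(1/\tau_0)} .
\]
We call the smaller cube on which $x\le\tau_0$ the \emph{core}. The
formula for $V$ shows that
\begin{equation}
J\asymp\ell^{-gm}\ \mbox{ on the core},\qquad
J\le C\max\{1,\ell^{-gm}\}\ \mbox{ everywhere}. \label{core}
\end{equation}

We shall also need the bounds
\begin{equation}
|t\partial_t\Phi|\le C,\qquad
\Lip(\phi)+\Lip(\log J)\le C\ell^{-m/n}. \label{lip}
\end{equation}
The first follows from (\ref{b2}). When $t=\ell$ we have
$W_t/x\le1/\tau_0$ and $|x\partial_x\log(W_t/x)|\le|g|$, which gives
the bound on $\phi$. The function $J$ is constant on the core, and
outside it $|\nabla\log J|\le C/|y|_\infty\le C\tau_0^{-1/n}$ by
(\ref{b2}).

The \emph{cubes of generation $j$} are the translates of
$\ell^j[-1,1]^n$ by elements of $2\ell^j\Z^n$. Successive generations
are nested because $1/\ell$ is odd.

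\begin{lemma}\label{iterate}
There exists $R<M/2$ with the following property. For all small enough
$\ell$ there is a coefficient matrix $A$ on $\R^n\times(0,1)$ with
$e\cdot Ae\le R$ and $e\cdot A^{-1}e\le R$, and a positive solution $u$
of $\nabla\cdot A\nabla u=0$ which tends uniformly to zero as $t\to0$.
The functions $w_j(y):=\ell^{-j}u(y,\ell^j)$ have mean $1$ over
$[-1,1]^n$, vary by a factor of at most $2$ on each cube of generation
$j$, and satisfy $w_0=1$ and
\begin{equation}
\tfrac12\,w_j(y)J(\ell^{-j}y)\le w_{j+1}(y)\le
2\,w_j(y)J(\ell^{-j}y). \label{product}
\end{equation}
\end{lemma}

\Proof Put $\phi_j(y):=\ell^j\phi(\ell^{-j}y)$ and
$\Psi_j:=\phi_0\circ\cdots\circ\phi_{j-1}$, with $\Psi_0$ the identity.
We define $w_j$ to be the Jacobian of $\Psi_j$, so that $w_0=1$ and
\[
w_{j+1}(y)=w_j(\phi_j(y))\,J(\ell^{-j}y).
\]
If $L_j:=\ell^j\,\Lip(\log w_j)$ then $L_0=0$ and (\ref{lip}) gives
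\[
L_{j+1}\le C\ell^{1-m/n}(L_j+1).
\]
Since $m<n$, the number $L:=\sup_jL_j$ tends to zero with $\ell$. The
map $\phi_j$ takes each cube of generation $j$ onto itself, so the
stated properties of $w_j$ hold for small $\ell$.

In the layer $\ell^{j+1}\le t\le\ell^j$ put
$Y:=\ell^j\Phi(\ell^{-j}y,\ell^{-j}t)$ and
\[
v(y,t):=\Psi_j(Y),\qquad
u(y,t):=\ell^jw_j(Y)\,u_0(\ell^{-j}y,\ell^{-j}t).
\]
By (\ref{ends}) the definitions in adjacent layers agree at $t=\ell^j$,
where $v=\Psi_j$ and $u=\ell^jw_j$. So $u$ and $v$ are locally
Lipschitz for $t>0$. Since $gm<1$, (\ref{core}) gives
$\sup\ell J<1$ for small $\ell$, and then $u\to0$ uniformly as $t\to0$.

Let $E:=\nabla u$ and define $F$ by
\[
F\cdot\xi=\det(\nabla v_1,\dots,\nabla v_n,\xi),\qquad\xi\in\R^N .
\]
Piola's identity states that $\nabla\cdot F=0$ weakly. Let $E^0$ and
$F^0$ be the corresponding fields for $u_0$ and $\Phi$. In the $j$th
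layer the chain rule gives, almost everywhere,
\[
F=wF^0,\qquad
E=w\Big(E^0+u_0\sum_{i=1}^n\ell^j(\partial_i\log w_j)(Y)\,
\nabla\Phi_i\Big).
\]
Here $w=w_j(Y)$, and all functions belonging to the block are evaluated
at $(\ell^{-j}y,\ell^{-j}t)$. Since $F^0\cdot\nabla\Phi_i=0$, we deduce
from (\ref{jac}) and (\ref{b1}) that
\[
F_N=wW_{xt},\qquad
E\cdot F=w^2(W_{xt}^2-W_{xx}W_{tt})\ge(1-k_1^2)F_N^2 .
\]
We also have $E^0_N=W_{xt}$, and $u_0|\partial_t\Phi|\le CW_{xt}$ by
(\ref{b1}) and (\ref{lip}). Hence $E_N=F_N(1+O(L))$. If
$X:=F_N^2/(E\cdot F)$, the left-hand side of (\ref{pair}) divided by
$E\cdot F$ therefore equals
\[
X+|1-X|+O(L)\le\frac{1+k_1^2}{1-k_1^2}+O(L).
\]

Fix $R$ with $(1+k_1^2)/(1-k_1^2)<R<M/2$, and take $\ell$ so small that
the last bound is less than $R$. The vectors $E/w$ and $F/w$ are
bounded by $C_\ell$, and their scalar product is at least $c_\ell>0$,
uniformly in $j$. These pairs therefore lie in a compact set on which
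(\ref{pair}) holds. Lemma \ref{matrix} provides a coefficient matrix
with $A\nabla u=F$.

\begin{theorem}\label{sharp}
Let $U$ be any bounded region in $\R^N$ with $C^1$ boundary, and let
$K>1$. As $A$ ranges over the coefficient matrices satisfying
{\rm(N)},
\[
\inf_A\dim\omega=N-1-k^2 .
\]
If $0<\alpha<\kappa$ or $\alpha>1/\kappa$, and if $\mu(\alpha)<N-1$,
then
\[
\sup_A\dim S_\alpha=N-1-\mu(\alpha).
\]
The exponents $\alpha_\pm$ in Corollary \ref{pointwise} cannot be
improved. The same is true of $\beta(q)$ in Theorem \ref{moments}
whenever $k|\beta(q)|<\sqrt{N-1}$, and in particular for $q=2$.
\end{theorem}

\Proof We first transfer the example of Lemma \ref{iterate} to $U$.
Choose coordinates in which $U$ is given near $0\in\partial U$ by
$t>\psi(y)$, where $\psi(0)=0$ and $\nabla\psi(0)=0$. The map
$T(y,t):=(y,t+\psi(y))$ preserves volume, and $u\circ T^{-1}$ solves
the equation with matrix $(DT\,A\,DT^{\rm t})\circ T^{-1}$. We use this
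matrix in a small ball about $0$ and the identity in the rest of $U$.
Since $DT(0)=I$ and $R<M/2$, the ball can be chosen so small that the
new matrix, again called $A$, satisfies
\begin{equation}
\nu\cdot A\nu\le R',\qquad\nu\cdot A^{-1}\nu\le R' \label{separate}
\end{equation}
near $\partial U$, for some $R'<M/2$. In particular (N) holds.

We identify the boundary near $0$ with a neighbourhood of $0$ in
$\R^n$. By the boundary and interior Harnack inequalities, the decay
exponents at a point $y$ near $0$ are the lower and upper limits of
$\log u(y,\ell^j)/\log\ell^j$. Using (\ref{cfms}) as well, we have
\begin{equation}
\omega(P)\le C_\ell\int_Pw_j \label{cube}
\end{equation}
for all small cubes $P$ near $0$, where $j$ is the generation of $P$.

To prove the first formula take $g=1$ and $0<m'<m<k^2$. The pair $m,g$
is admissible. In this case $V(1/\tau_0)\ge1$ and
$V'(\xi)\le C\xi^{-1-\eps}$ for $\xi\ge1$. Fix $q$ with
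$1/(1+\eps)<q<1$. The mean of $J^q$ over $[-1,1]^n$ is then at most
\[
\tau_0^{1-q}\int_0^\infty V'(\xi)^q\,{\rm d}\xi\le C\ell^{m(1-q)} .
\]
Integrating the $q$th power of (\ref{product}) over each cube of
generation $j$, we find by induction that
\[
\int_{[-1,1]^n}w_j^q\le2^n\big(C\ell^{m(1-q)}\big)^j .
\]
Call a cube of generation $j$ light if $w_j\le\ell^{-jm'}$ at one of
its points, and heavy otherwise. By (\ref{cube}) the light cubes near
$0$ have total elliptic measure at most
\[
C_\ell\,\ell^{-jm'(1-q)}\int_{[-1,1]^n}w_j^q
\le C_\ell\big(C\ell^{(m-m')(1-q)}\big)^j .
\]
This is summable in $j$ if $\ell$ is small. So $\omega$-almost every
point near $0$ lies in a heavy cube for all large $j$. Since $w_j$ has
mean $1$, there are at most $\ell^{-j(n-m')}$ heavy cubes of generation
$j$ in $[-1,1]^n$. Neighbourhoods of $0$ have positive measure by
(\ref{cfms}), so $\dim\omega\le n-m'$. We let $m'\to k^2$ and combine
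this with Theorem \ref{main}.

For the second formula choose $\alpha'$ close to $\alpha$ but further
from $1$, and choose $k'<k$ close to $k$. Put $\kappa':=1-k'^2$ and
\[
m:=\frac{(1-\sqrt{\kappa'\alpha'})^2}{k'^2},\qquad
g:=\frac{1-\alpha'}m .
\]
Then $m$ is close to $\mu(\alpha)$, so $0<m<n$, and $1-gm=\alpha'>0$.
Direct calculation gives
\[
1-g=\Big(\frac{\sqrt{\kappa'}-\sqrt{\alpha'}}
{1-\sqrt{\kappa'\alpha'}}\Big)^2,\qquad
1+\sqrt{(1-g)\alpha'}=\frac{1-\alpha'}{1-\sqrt{\kappa'\alpha'}},
\]
the quotient in brackets being positive in both ranges of $\alpha'$.
Hence $k_0=k'$ and the pair is admissible.

The core contains at least $C^{-1}\ell^{m-n}$ cubes of generation $1$,
including the central one. Repeating this selection inside each chosen
cube defines a self-similar set $\Sigma$ which satisfies the open set
condition. Its dimension is at least $n-m-o(1)$ as $\ell\to0$, and
every neighbourhood of $0$ contains a similar copy of $\Sigma$ lying in
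$\Sigma$. If $y\in\Sigma$ then (\ref{core}) and (\ref{product}) give
\[
C^{-j}\ell^{j\alpha'}\le u(y,\ell^j)\le C^j\ell^{j\alpha'} .
\]
Both decay exponents at $y$ are therefore within
$\log C/\log(1/\ell)$ of $\alpha'$. For small $\ell$ the points of
$\Sigma$ near $0$ thus belong to $S_\alpha$. Since $m$ may be taken
arbitrarily close to $\mu(\alpha)$, the second formula follows.

In particular $S_\alpha$ can be non-empty for every $\alpha$ in
$(\alpha_-,\kappa)$ or $(1/\kappa,\alpha_+)$, so $\alpha_\pm$ are
optimal. Finally let $k|\beta(q)|<\sqrt{N-1}$ and define $\alpha$ by
(\ref{legendre}), so that $\mu(\alpha)<N-1$ by (\ref{legendre2}). If
(\ref{mom}) held for some $\beta>\beta(q)$ and every $A$, then
(\ref{count}) would give
$\dim S_\alpha\le\max\{0,N-1-(\beta-\alpha q)\}$ for every $A$. This
contradicts the second formula. For $q=2$ we have
$k\beta(2)=2k/(1+k^2)<1$.

\medskip
\Note Each of these operators is uniformly elliptic, but the
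construction gives no bound on $\Lambda$ as the exponents approach
their limits. If $k\sqrt{N-1}\ge1$ then $\alpha_-=0$. In that case (N)
implies no fixed H\"older exponent at the boundary, although it still
forces $\dim\omega\ge N-1-k^2$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Perturbation of the domain}

Let $U_\eps:=\{x\in U:d(x)>\eps\}$, and let $\lambda_i(U)$ and
$\lambda_i(U_\eps)$ be the Dirichlet eigenvalues of $H$ in the two
sets. Their difference is governed by the case $q=2$ of the results
above, for which $\beta(2)-1=2/M$.

\begin{theorem}\label{eigen}
Assume {\rm(N)}. If $s<2/M$ then there are constants $c_i$ such that
\[
0\le\lambda_i(U_\eps)-\lambda_i(U)\le c_i\eps^s
\]
for each $i$ and all small enough $\eps$. If $s>2/M$ then there is a
coefficient matrix satisfying {\rm(N)} for which this fails when $i=1$.
\end{theorem}

\Proof Let $0<s<2/M$ and $Hf=\lambda f$. Then $u:=|f|$ is bounded and
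continuous and satisfies $-\nabla\cdot A\nabla u\le\lambda u$. If
$\gamma<1$ then $|\nabla\rho^\gamma|\ge1$ near the boundary, so Lemma
\ref{key} applies with $q=2$, just as in the proof of Theorem
\ref{moments}. It gives
\[
\int_U\big(|\nabla f|^2d^{-s}+f^2d^{-s-2}\big)<\infty .
\]
We now use a cut-off as in \cite[Section 4]{D}. Let
$\chi:=\min\{1,(d/\eps-2)_+\}$. For all $f$ of unit $L^2$ norm in the
span of the first $i$ eigenfunctions we obtain
\[
Q(\chi f)\le Q(f)+C\eps^s,\qquad\|\chi f\|_2^2\ge1-C\eps^{s+2}.
\]
The first statement follows from the min-max principle.

For the converse let $f$ and $f_\eps$ be normalised non-negative ground
states in $U$ and $U_\eps$. Extend $f_\eps$ by zero and write
$f_\eps=cf+w$, where $w$ is orthogonal to $f$. The number
$\delta:=1-\lambda_1(U)/\lambda_2(U)$ is positive, and $w=-cf$ outside
$U_\eps$. Hence
\[
\lambda_1(U_\eps)-\lambda_1(U)=Q(w)-\lambda_1(U)\|w\|_2^2
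\ge\delta\,Q(w)\ge\delta c^2\int_{\{d<\eps\}}A\nabla f\cdot\nabla f .
\]
Suppose that the left-hand side is $O(\eps^s)$, where $s>2/M$. Then
$Q(w)\to0$, so $c^2\to1$. Integrating from the boundary in local
coordinates gives
\[
\int_{\{d<\eps\}}f^2\le C\eps^2\int_{\{d<C\eps\}}|\nabla f|^2
=O(\eps^{2+s}).
\]
The maximum principle shows that $G\le Cf$ near the boundary. So
(\ref{mom}) holds for $q=2$ and all $\beta<1+s$. Since $1+s>\beta(2)$,
Theorem \ref{sharp} shows that this cannot be true of every $A$.

\medskip
\Note Davies \cite{D} proved the rate $\eps^{2/c}$ under the Hardy
inequality
\[
\int_Uf^2/\tilde d^{\,2}\le c^2\big(Q(f)+a\|f\|_2^2\big),
\qquad\mbox{where }A\nabla\tilde d\cdot\nabla\tilde d\le1 .
\]
For $c>2$ his example of optimal decay has a weight which degenerates
at the boundary. If $\partial U$ is $C^2$ then our examples satisfy
(\ref{separate}) with $\nu=\nabla d$, so that
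$|\nu\cdot\nabla f|^2\le R'A\nabla f\cdot\nabla f$ near the boundary.
The one-dimensional Hardy inequality along the normals then gives his
hypothesis, with $\tilde d=\min\{d,r_0\}/\sqrt{R'}$ and any $c>2R'$, in
particular with $c=M$. Thus for every $c>2$ the power $2/c$ is optimal
even among uniformly elliptic operators in a ball. Under (E) the two
bounds in (\ref{separate}) cannot both be attained at one point with
$R'=K$. This is why Theorem \ref{eigen} allows every
$s<2K/(K^2+1)$ in that class, which exceeds the value $1/K$ conjectured
in \cite[Section 5]{D}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Irregular regions}

We now drop the assumption that $\partial U$ is $C^1$, and replace
$\rho$ by the Green function $G_0$ of the Laplacian. We assume that
\begin{equation}
\int_U\frac{f^2}{d^2}\le C\int_U|\nabla f|^2
\quad\mbox{for }f\in W^{1,2}_0(U),\qquad
G_0\le Cd^\gamma\quad\mbox{near }\partial U, \label{rough}
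\end{equation}
for some $\gamma>0$. These conditions do not involve $A$. They hold
with $\gamma=1$ if $U$ is convex, and with some $\gamma>0$ if the
complement of $U$ satisfies a uniform capacity density condition
\cite{A}. The second makes every boundary point regular for the
Laplacian, and hence for $H$ \cite{LSW}.

\begin{theorem}
Under the assumptions {\rm(E)} and (\ref{rough}) we have
\[
\dim\omega\ge N-2+(1-k^2)\gamma .
\]
\end{theorem}

\Proof Let $q>1$ and $0<s<\beta(q)-1$. By (E) and (\ref{cs}), Lemma
\ref{key} applies with $u=G$, $h=G_0$, $B=I$ and $\kappa_0=\kappa$. It
shows that the functions
$\eta(G^{q/2}-\delta)_+(G_0+\delta)^{-s/2}$, which lie in
$W^{1,2}_0(U)$, have Dirichlet integrals bounded independently of
$\delta\in(0,1)$. Hardy's inequality now implies that
$G^qG_0^{-s}d^{-2}$ is integrable near the boundary. Therefore
\[
\int_{\{d<r\}}G^q\le Cr^{2+\gamma s}.
\]

Extend $G$ by zero, so that it is a subsolution away from $x_0$. With
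$Z_r$ as before, put $m_z:=\sup_{B(z,4r)}G$ for $z\in Z_r$. The local
bound for subsolutions gives
\[
\sum_{z\in Z_r}m_z^q\le Cr^{-N}\int_{\{d<8r\}}G^q
\le Cr^{2-N+\gamma s}.
\]
If $\varphi$ is smooth and vanishes near $x_0$ then
$\int\varphi\,{\rm d}\omega=-\int_UA\nabla G\cdot\nabla\varphi$. Taking
$\varphi$ to be a cut-off function and using Caccioppoli's inequality,
we obtain $\omega(B(z,2r))\le Cr^{N-2}m_z$. Hence
\[
\sum_{\{z\in Z_r:\,m_z\ge r^a\}}\omega(B(z,2r))
\le Cr^{\gamma s-a(q-1)} .
\]
If $a<\kappa\gamma$ we can choose $q$ and $s$ so that this power of $r$
is positive. The Borel--Cantelli lemma then shows that
$\omega(B(w,r))=O(r^{N-2+a})$ for $\omega$-almost every $w$. The
theorem follows by the mass distribution principle.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
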